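\documentclass[letterpaper,10pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]

\newcommand{\D}{\Delta}
\newcommand{\Sg}{\Sigma}
\newcommand{\bd}{\mathsf{bd}}
\newcommand{\holes}{\mathsf{holes}}
\newcommand{\tw}{\mathsf{tw}}

\begin{document}
\title{Tight Bounds for Redundant Vertices and Vital Linkages}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Sg$ be a surface of Euler genus $g$, and let $t(\Sg,k)$ be the least number of concentric cycles that make a vertex of a graph in $\Sg$ redundant for the $k$ disjoint paths problem. We prove that
$t(\Sg,k)=2^{\Theta(k+\min\{g,k^2\})}$, with absolute implied constants.

We also determine the growth of the linkage function of Robertson and Seymour: the largest treewidth of a graph with a vital linkage of order $k$ is $2^{\Theta(k^2)}$. The best previous bounds were $2^{\Omega(k)}$ and $2^{\mathrm{poly}(k)}$.
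\end{abstract}

\maketitle

\section{Introduction}

In~\cite{gm13}, Robertson and Seymour solve the $k$ disjoint paths problem by repeatedly deleting a vertex that does not affect the answer. Their algorithm is correct because of the following theorem from~\cite{gm21}. A \emph{linkage} of \emph{order} $k$ is a union of $k$ disjoint paths. It is \emph{vital} in $G$ if it spans $G$ and no other linkage in $G$ joins the same pairs of ends.

\begin{theorem}
For each $k$, the graphs with a vital linkage of order at most $k$ have bounded treewidth.
\end{theorem}

We write $\ell(k)$ for the largest treewidth of such a graph. This is the \emph{linkage function}. Kawarabayashi and Wollan~\cite{kw} gave a shorter proof that it is finite, and Cavallaro, Gorsky, Kreutzer, Thilikos and Wiederrecht~\cite{cgktw} recently proved that $\ell(k)\le 2^{\mathrm{poly}(k)}$. The best lower bound has been $2^{\Omega(k)}$, due to Adler and Krause~\cite{ak}. Their examples are planar, and for planar graphs this is the right order~\cite{planar}.

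The corresponding question for surfaces goes back to~\cite{gm7}. To state it we fix some terminology, most of which comes from Geelen, Huynh and Richter~\cite{ghr}. Graphs may have loops and parallel edges. Surfaces are compact and connected, and we write $g(\Sg)$, $\bd(\Sg)$ and $\holes(\Sg)$ for the Euler genus, the boundary and the number of boundary components (\emph{holes}) of $\Sg$. A \emph{$\bd(\Sg)$-path} is an arc that meets $\bd(\Sg)$ exactly in its ends.
\begin{itemize}
\item A \emph{pattern} $\Pi$ of size $k$ in $G$ consists of disjoint sets $\{s_1,t_1\},\dots,\{s_k,t_k\}$ of vertices, called \emph{terminals}. We permit $s_i=t_i$.
\item A \emph{$\Pi$-linkage} is a linkage whose $i$th path joins $s_i$ to $t_i$.
\item A vertex $v$ is \emph{redundant} unless $G$ has a $\Pi$-linkage and $G-v$ has none.
\item A \emph{nest} in an embedded graph is a family of disjoint cycles that bound nested closed disks. A vertex is \emph{$t$-protected} if it lies in the smallest disk of a nest of $t$ cycles whose largest disk has no terminal in its interior.
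\end{itemize}
Let $t(\Sg,k)$ be the least $t$ such that $t$-protected vertices are redundant, for all graphs in $\Sg$ and all patterns of size at most $k$. The first explicit bound on $t(\Sg,k)$ is \cite[Theorem 1.4]{ghr}. Mazoit~\cite{mazoit} improved it to $2^{O(k+g(\Sg))}$, while the planar examples give $t(\Sg,k)\ge 2^{\Omega(k)}$. Our first main theorem determines the exponent up to a constant factor, for every surface and every $k$.

\begin{theorem}\label{protect}
There are absolute constants $c_1,c_2>0$ such that, for every $k\geq 1$ and every surface $\Sg$ of Euler genus $g$,
\[
2^{c_1(k+\min\{g,k^2\})}\le t(\Sg,k)\le 2^{c_2(k+\min\{g,k^2\})}.
\]
\end{theorem}

Thus exponential dependence on the genus is necessary until the genus reaches about $k^2$, and beyond that point the order of the exponent no longer changes. Our second main theorem concerns arbitrary graphs.

\begin{theorem}\label{vital}
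$\ell(k)=2^{\Theta(k^2)}$.
\end{theorem}

The main result of~\cite{cgktw} bounds the treewidth by $\mathrm{poly}(k)\,2^{p(b)}$, where $p$ is a polynomial and $b\le\sqrt{2k}$ is the bidimensionality of the terminals. Theorem~\ref{vital} shows that $p$ must have degree at least four.

Our lower bounds are proved from scratch. The idea of making each new path push the earlier ones ahead of it is taken from~\cite{ak}; see also Kratochv\'il and Matou\v sek~\cite{km}. In~\cite{ak} each such step costs a new pair of terminals. We show that a step can be paid for with at most three crossings, and $k$ paths can be forced to cross $\Omega(k^2)$ times.

The upper bounds use the untangling theorem of~\cite{ghr}, the theorem on clique minors from~\cite{gm13}, and the polynomial versions of the grid theorem~\cite{cc} and the structure theorem~\cite{gsw}. Each is stated where it is needed. The reduction to valleys follows~\cite{ghr,mazoit}, and the induction on strips ordered by width is Mazoit's. The use of the structure theorem, and of pumping along a vortex, goes back to~\cite{gm21}. We have not tried to optimize $c_1$ and $c_2$.

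Section~\ref{lower} gives the construction behind both lower bounds. Sections~\ref{webs} and~\ref{strips} contain the rerouting lemmas. In Section~\ref{main} we deduce the main theorems from a statement about nests, which is proved in Section~\ref{technical}.

\section{Forcing a Large Grid}\label{lower}

Both lower bounds come from the following theorem.

\begin{theorem}\label{construction}
Let $n$ be a positive multiple of $3$ and let $a=4n+7$. There is a graph $G$ with a vital linkage $L$ of order $2a$, and a drawing of $G$ in the plane, such that
\begin{itemize}
\item there are $a^2$ crossings, all between edges of $L$, and
\item $G$ contains an $N\times N$ grid with $N\ge 2^{n^2/2}$, drawn in the usual way in a disk that contains no crossing and no terminal.
\end{itemize}
\end{theorem}

\begin{proof}
In the square $Q=[0,a+1]^2$, draw the \emph{wires} $V_i=\{i\}\times[0,a+1]$ and $H_i=[0,a+1]\times\{i\}$ for $i\in[a]$. Let $\Pi$ pair the two ends of each wire. The points of $[a]^2$ are the \emph{crossings}, and two crossings are \emph{adjacent} if they are at distance $1$.

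In coordinates with origin $(5/2,5/2)$, let $T$ be the tree formed by the segments
\[
\{0\}\times[0,3n-3],\quad [0,4n]\times\{3j\},\quad \{4i\}\times[3j,3j+1]\qquad(1\le i\le n,\ 0\le j<n).
\]
At each of the $m:=n^2$ leaves $(4i,3j+1)$ attach a \emph{tile} $[4i,4i+\tau]\times[3j+1,3j+2]$, where $\tau\in\{1,2,3\}$ is the \emph{type} of the tile. Choose the types so that a walk around $T$ passes $m/3$ tiles of type $1$, then $m/3$ of type $2$, and then $m/3$ of type $3$. The tiles are disjoint, and a tile of type $\tau$ contains $\tau$ crossings. Number the tiles so that the $i$th has type congruent to $i$ modulo $3$.

Let $\Phi$ be a thin regular neighbourhood of the union of $T$ and the boundaries of the tiles. Then $\Phi$ is a disk $D$ with the interiors of disks $D_1,\dots,D_m$ removed, one from each tile. The wires pass through $\Phi$ in short segments, whose ends we call \emph{ports}. Removing these segments breaks the wires into \emph{pieces}, and every piece contains a crossing. The ports of $\bd(D)$ that face a given tile form its \emph{socket}. They are consecutive on $\bd(D)$.

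A \emph{routing} is a family of $2a$ curves that join the pairs of $\Pi$ and are made of pieces, each used at most once, and disjoint arcs in $\Phi$ between ports. The wires themselves form a routing.

\begin{claim}\label{rigid}
In any routing, the arcs match the ports of each $D_i$ with the ports of a single socket, and this socket belongs to a tile of the same type.
\end{claim}

\begin{proof}[Subproof]
Let $V_i'$ and $H_j'$ be the curves with the ends of $V_i$ and $H_j$. Each $V_i'$ meets each $H_j'$, necessarily at a crossing. There are only $a^2$ crossings, and each lies on two pieces. So each $V_i'$ crosses each $H_j'$ exactly once, there are no other intersections or self-intersections, and every piece is used. Hence there is a homeomorphism $\phi$ of $Q$, fixing $\bd(Q)$, that takes each $V_i'$ to $V_i$ and each $H_j'$ to $H_j$. It permutes the crossings and preserves the cyclic order of the four directions at each of them.

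Join two adjacent crossings if the segment between them avoids $\Phi$. On each component of the resulting graph, $\phi$ agrees with a rigid motion, both on the crossings and on the directions at them. The crossings in each tile form a component. All other crossings form a single component, the \emph{frame}, because $T$ and the tiles do not separate the plane. The crossing $(1,1)$ is fixed by $\phi$, together with its directions, and therefore so is the frame.

Crossings in distinct tiles are not adjacent, so $\phi$ maps the crossings of each tile into one tile. As $\phi$ is a bijection, this defines a permutation $\sigma$ of the tiles that preserves types. A curve that leaves $D_i$ must therefore arrive next at a crossing of the frame adjacent to tile $\sigma(i)$, from the direction of that tile. Since every piece contains a crossing, it gets there by a single arc, which ends in the socket of tile $\sigma(i)$.
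\end{proof}

Divide $\bd(D)$ into six arcs $I_1,J_3,I_2,J_1,I_3,J_2$, in this cyclic order, so that $I_\tau$ contains the sockets of type $\tau$. Subscripts of these arcs are read modulo $3$. Choose disjoint $\bd(\Phi)$-paths $\gamma_1,\dots,\gamma_m$ that avoid the ports, where $\gamma_i$ joins $\bd(D_i)$ to $J_i$. They can be chosen one at a time, since cutting along them never disconnects $\Phi$. Choose a further such path $\gamma$, disjoint from the others, from $I_1$ to $I_2$. Let $R$ be a routing for which
\[
(|R\cap\gamma_1|,\dots,|R\cap\gamma_m|,|R\cap\gamma|)
\]
is lexicographically least, and put $N=|R\cap\gamma|$.

\begin{claim}\label{avoid}
The arcs of $R$ that end on $D_i$ avoid $\gamma_1,\dots,\gamma_{i-1}$.
\end{claim}

\begin{proof}[Subproof]
Erase the arcs that end on $D_i,\dots,D_m$. For each $l\ge i$, put a small disk $D_l'$ next to the socket that was matched with $D_l$, and join it to the ports of that socket by short arcs. These can be drawn to avoid the remaining arcs and $\gamma_1,\dots,\gamma_{i-1}$.

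Let $X=\bd(D)\cup\bigcup_{l<i}(D_l\cup\gamma_l)$. Since $D-X$ is an open disk, some homeomorphism of $D$ fixes $X$ and takes $D_l'$ to $D_l$ for all $l\ge i$. The erased arcs were disjoint, so they respected cyclic order. We may therefore choose the homeomorphism so that the images of the short arcs join the same ports as the erased arcs did. The image of the whole picture is a routing. Its intersections with $\gamma_1,\dots,\gamma_{i-1}$ are those of $R$, less those of the erased arcs. By the choice of $R$, the erased arcs had none.
\end{proof}

\begin{claim}
$N\ge 2^{m/2}$.
\end{claim}

\begin{proof}[Subproof]
Let $\Phi_i$ be the planar surface obtained by cutting $\Phi$ along $\gamma_1,\dots,\gamma_i$. Its outer boundary is again divided into six arcs, if for $l\le i$ we add $\bd(D_l)$ and both sides of $\gamma_l$ to $J_l$. The arcs of $R$ are cut into disjoint \emph{chords} of $\Phi_i$. Let $y_\tau(i)$ be the number of chords from $J_\tau$ to $J_{\tau+1}\cup I_\tau\cup J_{\tau+2}$.

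When such a chord is cut further, the two new ends at each cut lie in the same arc $J_l$. So one of its parts is again counted, and $y_\tau(i)$ is non-decreasing in $i$.

By Claims~\ref{rigid} and~\ref{avoid}, $\Phi_i$ has a chord $P$ from $I_i$ to $J_i$. It separates $J_{i+1}\cup I_{i+2}$ from $J_{i+2}\cup I_{i+1}$. Hence each chord counted by $y_{i+1}(i)$ joins $J_{i+1}$ to $J_i$, and each chord counted by $y_{i+2}(i)$ joins $J_{i+2}$ to $J_i$. All of these chords, and $P$ as well, are counted by $y_i(i)$. Writing $f_i=y_i(i)$ and $f_0=f_{-1}=0$, we obtain
\[
f_i\ge y_{i+1}(i)+y_{i+2}(i)+1\ge f_{i-2}+f_{i-1}+1.
\]
So $f_m\ge2^{m/2}$. Since $3$ divides $m$, every chord counted by $f_m$ meets $\gamma$.
\end{proof}

Regard the curves of $R$ as disjoint paths, forming a linkage $L$; the crossings are not vertices. Take $N$ close parallel copies of $\gamma$. Put a vertex wherever a copy meets $R$, and add as edges the segments of each copy between consecutive vertices. This gives a graph $G$ containing an $N\times N$ grid whose columns lie in $L$.

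Any $\Pi$-linkage $L'$ in $G$ is a routing, and it meets each $\gamma_i$ at most as often as $R$ does. By the choice of $R$, it meets every close parallel copy of $\gamma$ at least $N$ times. Apply this to copies between consecutive rows of the grid, and just outside the first and last rows. It follows that $L'$ contains both edges of $L$ at every vertex of the grid. So $L'$ uses no added edge, and $L'=L$.
\end{proof}

\section{Linkages in a Web}\label{webs}

We now turn to the upper bounds, for which we may assume $k\ge2$. Put $q=6k$. A \emph{vital pair} $(G,L)$ is a graph together with a vital linkage of order at most $k$. The edges outside $L$ are \emph{rungs}. A vital pair stays vital if we delete a rung or a path of $L$, contract or subdivide an edge of $L$, or extend a path of $L$ by a pendant edge. We subdivide edges of $L$ without comment.

Robertson and Seymour~\cite[(6.1)]{gm13} show that a graph with a $K_q$-minor has a redundant vertex for every pattern of size at most $k$. This gives the first of the following two facts about vital pairs. The second holds because $L$ has no shortcut.
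\begin{itemize}
\item[(V1)] $G$ has no $K_q$-minor.
\item[(V2)] No rung joins two distinct vertices of the same path of $L$.
\end{itemize}

\begin{definition}
An \emph{$h$-drawing} of $(G,L)$ is an embedding of a subgraph $G_0$ of $G$ in a surface $\Sg$, with the following properties. Here a \emph{hidden path} is a maximal non-trivial subpath of $L$ with no edge in $G_0$.
\begin{itemize}
\item $g(\Sg)+\holes(\Sg)\le h$.
\item $G_0$ contains every rung and no terminal, the rungs avoid $\bd(\Sg)$, and $L\cap G_0$ is a union of disjoint $\bd(\Sg)$-paths.
\item For each arc $J$ of $\bd(\Sg)$, at most $h$ hidden paths have exactly one end in $J$.
\end{itemize}
\end{definition}

\begin{definition}
A \emph{web of depth $t$} in an $h$-drawing consists of a disk $\D$ in the interior of $\Sg$ and a nest $C_1,\dots,C_t$ in the interior of $\D$, numbered from the \emph{outside} inwards, such that
\begin{itemize}
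\item the edges of the nest are precisely the rungs, and
\item each component of $L\cap\D$ is a $\bd(\D)$-path whose successive intersections with the nest lie on $C_1,\dots,C_{d-1},C_d,C_{d-1},\dots,C_1$, for some $d\ge1$.
\end{itemize}
\end{definition}

Such a component is a \emph{valley} of \emph{depth} $d$, and its ends are \emph{feet} of depth $d$. The \emph{leg} of a foot is the part of its valley from the foot to $C_d$. A valley cuts $\D$ into two closed disks, and its \emph{pocket} is the one that avoids the open disk bounded by $C_d$. Every other valley in the pocket has smaller depth. A \emph{chain} is a sequence of distinct valleys, each in the pocket of the one before. Its \emph{sides} are the two arcs of $\bd(\D)$ between its first and last valleys.

\begin{lemma}\label{makeweb}
If a vital pair has an $h$-drawing with a nest of $t$ cycles, then deleting rungs and contracting edges of $L$ gives an $h$-drawing with a web of depth $t$. Every web of depth $t$ has a chain of $t$ valleys.
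\end{lemma}

\begin{proof}
Delete rungs, and contract edges of $L$ in the largest disk of a nest, for as long as some nest of $t$ cycles survives. Then the edges of the nest are precisely the rungs, and every vertex in its largest disk is on the nest. No edge of $L$ in this disk has both ends on one cycle, since we could reroute the cycle through it and contract it. So each such edge joins consecutive cycles.

Suppose a vertex $u$ of $C_i$ has both of its $L$-neighbours on $C_{i+1}$, and take $i$ maximum. These two edges bound a disk, between $C_i$ and $C_{i+1}$, with a subpath of $C_{i+1}$. By (V2) this subpath has an internal vertex. That vertex has no $L$-neighbour on $C_i$, so it has two on $C_{i+2}$, a contradiction. Hence a slight enlargement of the largest disk gives a web.

Since $L$ spans $G$, some valley has depth $t$. A valley of depth $d\ge2$ has a subpath of $C_{d-1}$ running across its pocket. By (V2) this subpath has an internal vertex, which lies on a valley of depth $d-1$. The chain is obtained by repeating this step.
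\end{proof}

Fix a web, and let $F_j$ be the set of feet of depth at least $j$. The \emph{$j$-links} are the paths left when the interiors of the valleys of depth at least $j$ are removed from $L$. Their ends are terminals or feet in $F_j$, and they avoid $C_j,\dots,C_t$. For $Z\subseteq\bd(\D)$, let $d_j(Z)$ be the number of $j$-links with exactly one end in $Z$.

For $i\le j$, a $j$-link consists of $i$-links joined by valleys of depth less than $j$. Therefore
\begin{equation}\label{mono}
d_j(Z)\le d_i(Z)\quad\text{if no valley of depth less than $j$ has exactly one foot in $Z$.}
\end{equation}
An interval of $\bd(\D)$ is \emph{$(j,d)$-thin} if $d_j(J)\le d$ for all its subintervals $J$. Shrinking $J$ until its ends are in $F_j$ and applying \eqref{mono}, we see that an $(i,d)$-thin interval is $(j,d)$-thin for all $j\ge i$.

Our first rerouting lemma replaces an arbitrary bound $h$ on thinness by a bound linear in $k$. Put $\rho=(h+1)q+1$.

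\begin{lemma}\label{thinning}
Let $I$ be a $(1,h)$-thin interval in which $4q^3(h\rho+1)(n+2h+5)$ feet, all of depth greater than $\rho+q$, are marked. Then some $(\rho,2q)$-thin subinterval of $I$ contains $n$ marked feet.
\end{lemma}

\begin{proof}
Suppose otherwise. We will find a $K_q$-minor. Order $I$ from left to right. Choose $4q^3$ disjoint subintervals, each with marked ends and with $(h\rho+1)(n+2h+5)$ marked feet, and call them alternately \emph{stations} and \emph{buffers}. The \emph{sector} of such an interval is the part of the web that lies between its first and last legs, inclusive, and strictly outside $C_{\rho+q}$.

Fix a station $S=[a,b]$. For $j\le\rho$, call a $j$-link \emph{local} if both its ends are feet and all feet on it lie in $S$. For a point $z\in S$ that is not a foot, let $c_j(z)$ be the number of local $j$-links with an end on each side of $z$. Then $c_j(z)\le h$. Write $x^-$ and $x^+$ for points just to the left and right of a foot $x$. No valley of depth less than $j$ has a foot of $F_j$ in its pocket, so
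\begin{equation}\label{cmono}
c_j(x^\pm)\le c_i(x^\pm)\qquad\text{for } i\le j \text{ and } x\in F_j.
\end{equation}

\begin{claim}\label{peak}
There are integers $\mu\ge q$ and $j$ with $q\le j<\rho$, and consecutive feet $x<y$ of $F_j$ in $S$ on different paths of $L$, such that both $c_j$ and $c_{j-q+1}$ take the values $\mu-1,\mu,\mu,\mu-1$ at $x^-,x^+,y^-,y^+$.
\end{claim}

\begin{proof}[Subproof]
Call a foot in $S$ \emph{bad} if it is an end of a non-local $j$-link for some $j\le\rho$. Following that link from the foot, we reach a first $1$-link with exactly one end in $S$. For fixed $j$ this $1$-link determines the foot, so at most $h\rho$ feet are bad. Hence there are open intervals $J_0\subset\dots\subset J_{h+1}$ in $S$ with marked ends, each containing the closure of the one before, such that $J_0$ contains $n$ marked feet and $J_{h+1}$ contains no bad foot.

Let $j_i=\rho-iq$ and let $\mu_i$ be the maximum of $c_{j_i}$ on $J_i$. The maximum of any $c_j$ on one of these intervals is attained next to a foot of $F_j$, so \eqref{cmono} gives $\mu_0\le\dots\le\mu_{h+1}\le h$. If $\mu_0<q$, then $J_0$ is $(\rho,2q)$-thin, contrary to assumption. So $\mu_i=\mu_{i+1}=:\mu\ge q$ for some $i$.

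Put $j=j_i-1$, so that $j_{i+1}=j-q+1$. Choose $x\in F_{j+1}$ with $x^+\in J_i$ and $c_{j+1}(x^+)=\mu$, and let $y$ be the next foot of $F_j$. As $x$ has depth greater than $j$, the legs of $x$ and $y$ meet $C_j$ in the distinct ends of a rung. By (V2) they lie on different paths of $L$.

By \eqref{cmono}, both $c_j$ and $c_{j-q+1}$ are at most $\mu$ on $J_{i+1}$, and both equal $\mu$ at $x^+$ and at $y^-$. Since $x$ and $y$ are not bad, both functions change by exactly one at $x$ and at $y$. The claim follows.
\end{proof}

A \emph{passage} through $S$ is a family of $q$ disjoint paths, using only the sector and the local links, from vertices of the nest on the leg of $a$ to vertices of the nest on the leg of $b$. Numbering the ends on each leg from the outside inwards, we associate with it a permutation of $[q]$. Following $q$ of the cycles gives the identity.

\begin{claim}\label{passage}
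For each $s\in\{2,\dots,q\}$, some passage moves $s$ and fixes every larger number.
\end{claim}

\begin{proof}[Subproof]
Use the notation of Claim~\ref{peak}, and put $j'=j-q+1$. Consider the $\mu$ links counted by $c_j(x^+)$. One of them, $e$, has left end $x$, and the others start to the left of $x$. A different one, $f$, has right end $y$, and the others finish to the right of $y$.

Since $c_j$ and $c_{j'}$ agree at $x^-$, a local $j$-link contains exactly one $j'$-link that passes over $x^-$ if its own ends are separated by $x^-$, and none otherwise. The same holds at $y^+$. So each of our $\mu$ links, followed from its left end, visits first its feet of $F_{j'}$ to the left of $x$, then those in $[x,y]$, and then those to the right of $y$.

Select $s$ of these links, including $e$ and $f$. For each one other than $e$, its \emph{left part} starts on $C_{j-1}$, runs up the leg of its left end, and follows the link to its last foot of $F_{j'}$ to the left of $x$. Let $G^-$ be the union of these $s-1$ left parts and the segments of $C_{j-s+1},\dots,C_{j-1}$ that start on the leg of $a$ and stop just before the leg of $x$. Each segment meets each left part. By Menger's theorem, $G^-$ has $s-1$ disjoint paths from the first vertices of the segments to the last vertices of the left parts. Define right parts of the links other than $f$, and a graph $G^+$, symmetrically.

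The graphs $G^-$ and $G^+$ are disjoint from each other, from $C_j$, and from the legs of $x$ and $y$. They meet the remaining middle parts of the selected links only in the ends of those parts. Join the paths in $G^-$ to the paths in $G^+$ through the middle parts. Reach $e$ by following $C_j$ from the leg of $a$ and going up the leg of $x$. Leave $f$ by going down the leg of $y$ and following $C_j$ to the leg of $b$. Finally, add segments of $C_{j+1},\dots,C_{j+q-s}$. In the resulting passage, the path that starts in position $s$ uses $e$ and finishes in a smaller position.
\end{proof}

Any choice of passages through the stations can be joined into $q$ disjoint paths. Indeed, each buffer has $q$ marked legs, along which the paths can change cycles one at a time without changing their order.

By Claim~\ref{passage}, at any station we can lower the position of a given path, unless it is already $1$. Reading the claim backwards, we can also arrange that the path finishing in a given position $s>1$ started in a smaller position. So $2q$ stations suffice to bring any given path to position $1$ and then to position $q$. At that point an unused part of a marked leg connects it to $C_{\rho+q}$.

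Divide the $2q^3$ stations into $q$ consecutive groups, and within each group connect every path to $C_{\rho+q}$. The $q$ paths and $q$ disjoint segments of $C_{\rho+q}$ give a $K_{q,q}$-minor, and hence a $K_q$-minor. This contradicts (V1).
\end{proof}

With cuts of size $O(k)$ available, a pumping argument costs only $2^{O(k\log k)}$.

\begin{lemma}\label{chain}
There is an integer $M=h^{O(1)}2^{O(k\log k)}$ such that no chain of $M$ valleys has two $(1,h)$-thin sides.
\end{lemma}

\begin{proof}
Let $r=4q$ and $m=(r+1)^3(r!+1)$. Suppose there is such a chain. The valleys in its first half have depth at least $M/2$. Mark their feet on one side and apply Lemma~\ref{thinning}; then do the same on the other side for the valleys selected. For a suitable $M$ of the stated size, we obtain a chain $P_0,\dots,P_m$ with $(\rho,2q)$-thin sides, whose valleys all have depth at least $\rho+r(rm^2+1)$.

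For $a\le b$, let $Z(a,b)$ be the set of feet that are in the pocket of $P_a$ but not in that of $P_b$. It consists of one interval from each side, and no valley has exactly one foot in it. So $d_j(Z(a,b))$ is non-increasing in $j$ and is at most $r$ for $j\ge\rho$. Summing over all $a<b$, we find $j$ with $\rho\le j\le\rho+r^2m^2$ such that
\begin{equation}\label{stable}
d_j(Z(a,b))=d_{j+r}(Z(a,b))\qquad\text{for all }a<b.
\end{equation}
For $Z=Z(a,b)$, an \emph{exit} of $Z$ is the end in $Z$ of a $j$-link counted by $d_j(Z)$. Let $G_Z$ be the subgraph induced by the valleys of depth at least $j$ with feet in $Z$ and the $j$-links with both ends in $Z$.

\begin{claim}\label{linked}
Let $b-a>r$, and let $X$ and $Y$ be disjoint sets of exits of $Z=Z(a,b)$ with $|X|=|Y|$. Then $G_Z$ has $|X|$ disjoint $X$--$Y$ paths that avoid the deepest vertex of $P_a$.
\end{claim}

\begin{proof}[Subproof]
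By \eqref{stable}, the $j$-links counted by $d_j(Z)$ lie one in each of the $(j+r)$-links counted by $d_{j+r}(Z)$. So from any exit we can follow $L$ within $G_Z$ to a foot of $F_{j+r}$, and then go down its leg to $C_{j+r-1}$. Call this path the \emph{tail} of the exit. The tails are disjoint.

On each side of the chain, $G_Z$ contains segments of the $r$ cycles $C_j,\dots,C_{j+r-1}$. Each tail meets all the segments on one side, and each of $P_{a+1},\dots,P_{a+r}$ meets all the segments on both sides. None of these paths contains the deepest vertex of $P_a$. A set of fewer than $|X|\le r$ vertices misses a tail from $X$, a tail from $Y$, a segment on each side, and one of these $r$ valleys. It therefore does not separate $X$ from $Y$, and Menger's theorem applies.
\end{proof}

Let $E$ be the set of exits of $Z(0,m)$. Let $\mathcal K_a$ be the set of $j$-links from $Z(0,a)$ to $Z(a,m)$, and let $X_a$ be the set of their ends in $Z(a,m)$. The pair $(|X_a|,E\cap Z(0,a))$ takes at most $(r+1)^2$ values. So we can select $r!+1$ positive indices, differing pairwise by more than $r$, for which it has a common value $(d,E')$.

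For consecutive selected indices $a<b$ there are $d$ disjoint paths from $X_a$ to $X_b$, obtained as follows. Each vertex of $X_a\cap X_b$ is a trivial path. Use Claim~\ref{linked} to join $X_a-X_b$ to the ends in $Z(a,b)$ of the links of $\mathcal K_b-\mathcal K_a$, and then follow those links. Concatenating over all consecutive pairs gives $d$ disjoint paths. Use them to label $X_a$ by $[d]$, for every selected $a$.

Let $L_a$ consist of the valleys of depth at least $j$ with feet in $Z(0,a)$, and the $j$-links with one end in $Z(0,a)$ and the other in $Z(0,m)$. This linkage pairs up $E'\cup X_a$, and so defines a perfect matching of $E'\cup[d]$. This set has $d_j(Z(0,a))\le r$ elements, so two selected indices $a<b$ give the same matching.

Extend $L_a$ along our $d$ paths from $X_a$ to $X_b$. The result joins the same pairs as $L_b$, and its vertex set is a proper subset of $V(L_b)$. Substituting it for $L_b$ contradicts the vitality of $L$.
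\end{proof}

\section{Linkages on Disks with Strips}\label{strips}

A \emph{flat grid of width $N$} in an $h$-drawing is a rectangle $\D$ in the interior of $\Sg$ such that $L\cap\D$ consists of $N$ vertical segments, called \emph{columns}, and the rungs form at least $2N$ horizontal paths in $\D$, each meeting every column. The ends of the columns are the \emph{feet}. The \emph{links} are the paths left when the interiors of the columns are removed from $L$. In a web, a link means a $1$-link. In either setting, (V2) implies the following.
\begin{itemize}
\item[(V3)] Two consecutive feet on the same path of $L$ are the ends of one component of $L\cap\D$. In particular, no link joins consecutive feet.
\end{itemize}
A \emph{band} is a non-empty set of links that matches an interval of feet with a disjoint interval, preserving or reversing their order. The two intervals are its \emph{ends}.

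The next lemma is the source of the exponent $k^2$.

\begin{lemma}\label{grid}
Suppose that, in a flat grid of width $N$, the links containing no terminal can be partitioned into at most $B$ bands, where $B\ge1$. Then
\[
N\le5^Bk\qquad\text{and}\qquad N\le 2k^2\,15^{40k^2}B.
\]
\end{lemma}

The proof uses the following form of \cite[Theorem 2.6]{ghr}.

\begin{theorem}[Geelen, Huynh and Richter]\label{untangle}
Suppose that $p$ disjoint $\bd(\Sg)$-paths have no end on a non-separating $\bd(\Sg)$-path $P$. Then the same pairs of ends can be joined by disjoint $\bd(\Sg)$-paths that meet $P$ at most $2p$ times in total.
\end{theorem}

\begin{proof}[Proof of Lemma~\ref{grid}]
Take a partition into as few bands as possible, and let their sizes be $w_1\ge w_2\ge\cdots$. Let $\Omega_n$ be the surface obtained from $\D$ by attaching a strip along the ends of each of the first $n$ bands, so that the links of the band run side by side along the strip. The remaining feet lie on $\bd(\Omega_n)$, and we call them \emph{free}.

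\begin{claim}\label{realize}
Suppose that at most $p$ pairs of free feet are joined by disjoint curves in $\Omega_n$, and that $w_i>2\cdot3^{n-i}p$ for all $i\le n$. Then they are joined by disjoint paths of $G$ in $\Omega_n$. If $n\ge1$, these paths can be chosen to omit a link of the $n$th band.
\end{claim}

\begin{proof}[Subproof]
For $n=0$ we must realize a non-crossing matching of feet in the grid. Join top feet in columns $i<i'$ through row $\lceil(i'-i)/2\rceil$, and treat pairs of bottom feet symmetrically. This leaves $N$ middle rows, in which the paths from top to bottom can change columns one at a time.

For $n\ge1$, an arc across the $n$th strip is non-separating. By Theorem~\ref{untangle} and an isotopy, we may assume that the curves meet this strip in at most $2p<w_n$ of its links. What remains is a family of at most $3p$ curves in $\Omega_{n-1}$, and we apply induction.
\end{proof}

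Let $p_n=N-w_1-\dots-w_n$, which is the number of paths that $L$ forms in $\Omega_n$. Since $L$ is vital, Claim~\ref{realize} shows that for each $n\ge1$ there is $i\le n$ with $w_i\le2\cdot3^{n-i}p_n$. With $s=n-i+1$, this gives
\[
p_{i-1}\le p_n+sw_i\le(1+2s3^{s-1})p_n\le5^sp_n.
\]
By induction,
\begin{equation}\label{five}
N=p_0\le5^np_n.
\end{equation}
When all bands have been attached we have $p_n\le k$, which proves the first bound. For the second, put $n=40k^2$. We may assume that there are at least $n$ bands.

A \emph{root} is a foot whose link ends at a terminal. The paths of $L$ match the roots in at most $k$ pairs.

\begin{claim}\label{feasible}
These pairs can be joined disjointly using at most $k^2$ curves in $\Omega_n$, together with links outside the first $n$ bands.
\end{claim}

\begin{proof}[Subproof]
Euler's formula gives $g(\Omega_n)+\holes(\Omega_n)=n+1$. Each hole alternates between sides of strips and arcs of $\bd(\D)$. Call a hole \emph{plain} if the links match its free feet among themselves without crossings, with respect to the cyclic order of the hole.

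A plain hole contains at least three sides of strips. Indeed, if it had only one, some link would join consecutive feet, contrary to (V3). If it had two, then (V3) would force its links to run in order from one of its arcs of $\bd(\D)$ to the other. The two sides would belong to different strips, since $n>1$, and these links would merge the two bands into one.

So at most $2n/3$ holes are plain, and the genus and the number of other holes sum to more than $13k^2$. At most $2k$ holes contain roots; call the others \emph{rootless}. One of the following holds.
\begin{itemize}
\item[(a)] $g(\Omega_n)\ge2k^2$.
\item[(b)] At least $k^2$ rootless holes contain the four ends of two crossing links.
\item[(c)] At least $8k^2$ rootless holes have a link to another hole.
\end{itemize}

In case (c) we first find $k^2$ disjoint pairs of rootless holes, each pair connected by a \emph{jump}. Take a maximal family of disjoint pairs of rootless holes joined by a link. If it has $k^2$ members, these links are the jumps. Otherwise, let $U$ consist of the holes in this family and the holes with roots. At least $6k^2$ holes outside $U$ have a link to a hole in $U$; choose one such link for each. The roots divide the holes of $U$ into at most $4k^2$ arcs and circles. Within each of these, pair consecutive ends of chosen links, leaving at most one unpaired. Join each pair by a curve running close to the hole. We obtain at least $k^2$ jumps, each made of two links and a curve. These curves are disjoint and enclose no root.

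Now take a sphere with copies of the holes that contain roots, oriented consistently with $\Omega_n$ if $\Omega_n$ is orientable. By cutting it open to a disk and drawing chords, we can join the pairs of roots with at most $\binom k2$ crossings. Remove each crossing as follows. In case (a), insert a handle or a crosscap, according to whether $\Omega_n$ is orientable. In case (b), make a hole at the crossing and use two crossing links. In case (c), make a hole on each side of the crossing, along one of the two curves, and use a jump.

Add further holes, handles or crosscaps away from the curves until the surface is homeomorphic to $\Omega_n$. By the classification of surfaces, the homeomorphism can be chosen to take the ends of all our curves to the intended feet. The curves within jumps are drawn last, close enough to their holes to avoid the others. Each crossing costs at most two links, so there are at most $k+2\binom k2=k^2$ curves.
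\end{proof}

Claims~\ref{realize} and~\ref{feasible} and the vitality of $L$ give $w_n\le3^nk^2$. Thus $p_n\le k+3^nk^2B$, and the second bound follows from \eqref{five}.
\end{proof}

\section{Redundant Vertices and Vital Linkages}\label{main}

Both upper bounds are consequences of the next theorem, which we prove in Section~\ref{technical}.

\begin{theorem}\label{nest}
If a vital pair has an $h$-drawing with a nest of $t$ cycles, then $t\le h^{O(1)}2^{O(k^2)}$. If, in addition, every hidden path contains a terminal, then $t\le k\,2^{O(h)}$.
\end{theorem}

To apply it to arbitrary graphs we need the structure theorem. A graph is \emph{$\eta$-almost embeddable} if, after deleting a set $A$ of at most $\eta$ vertices, it can be written as $G_0\cup G_1\cup\dots\cup G_s$ with $s\le\eta$, where
\begin{itemize}
\item $G_0$ is embedded in a surface of Euler genus at most $\eta$ with $s$ holes, and meets the boundary only in vertices;
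\item the \emph{vortices} $G_1,\dots,G_s$ are disjoint, and $G_i$ meets $G_0$ exactly in the vertices $u_1,\dots,u_n$ of the $i$th hole, listed in cyclic order; and
\item $G_i$ has a path-decomposition $(B_1,\dots,B_n)$ with $u_j\in B_j$ and $|B_j|\le\eta$.
\end{itemize}
Cliques in such a graph have size $O(\eta)$. The \emph{torso} of a bag in a tree-decomposition is the graph induced by the bag, with its intersection with each neighbouring bag made into a clique.

\begin{theorem}[Gorsky, Seweryn and Wiederrecht~\cite{gsw}]\label{structure}
Every graph with no $K_q$-minor has a tree-decomposition whose torsos are $q^{O(1)}$-almost embeddable.
\end{theorem}

We also use the theorem of Chekuri and Chuzhoy~\cite{cc} that treewidth $r^{O(1)}$ forces an $r\times r$ grid minor, and hence a wall of comparable size.

\begin{lemma}\label{reduce}
There is a constant $c$ such that, if $(G,L)$ is a vital pair with $\tw(G)\ge(kt)^c$, then some vital pair has a $k^{O(1)}$-drawing with a nest of $t$ cycles.
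\end{lemma}

\begin{proof}
By (V1) and Theorem~\ref{structure}, $G$ has a tree-decomposition with $\eta$-almost embeddable torsos, where $\eta=k^{O(1)}$. Take a bramble $\mathcal B$ of order $\tw(G)+1$ and a bag $W$ that meets all its members~\cite{st}. Delete the paths of $L$ that avoid $W$, and contract each remaining component of $L-W$ onto one of its $L$-neighbours in $W$. After removing loops and parallel edges, we have a vital pair $(G^*,L^*)$ in which $G^*$ is a subgraph of the torso of $W$.

The members of $\mathcal B$ that avoid the deleted paths give a bramble in $G^*$. Let $X$ meet all of its members, with $|X|\le\tw(G^*)+1$. Then every member of $\mathcal B$ meets $X$ or one of at most $2|X|+k$ components of $G-W$. A member that meets such a component also meets its neighbourhood, which is a clique in the torso. Therefore
\[
\tw(G)\le O(\eta)\,(\tw(G^*)+k).
\]

Let $A,G_0,\dots,G_s$ witness that $G^*$ is $\eta$-almost embeddable. Form $G_0^+$ from $G_0$ by adding a cycle along each hole, and cap the holes with disks. In a tree-decomposition of $G_0^+$, replace each boundary vertex $u_j$ by $B_j$ and add $A$ to every bag. This shows that $\tw(G^*)\le O(\eta)\,(\tw(G_0^+)+1)$. By taking $c$ large, we may thus assume that $G_0^+$ has a wall whose size is any given polynomial in $k$ and $t$.

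Take $9\eta+1$ large subwalls, far from each other and from the perimeter. Suppose each has a non-contractible cycle. Disjoint non-contractible cycles fall into at most $3\eta$ homotopy classes~\cite[Section 4.2]{mt}, so four of these cycles are homotopic. Two of the four then separate the other two from each other, which the rest of the wall prevents. So some subwall has only contractible cycles, and hence lies in a disk.

This plane wall contains more than $3\eta+2k$ nests of $t+1$ cycles with pairwise disjoint disks. One of these disks contains no cap, no terminal and no $L^*$-neighbour of $A$. Its inner $t$ cycles form a nest in $G_0$ that avoids the holes.

Delete all rungs outside this nest, and add a pendant edge at every terminal. Reopen the holes, slightly smaller than before. For each edge of $L^*$ outside $G_0$, draw a short initial segment of it at each end that it has in $G_0$. If the edge belongs to a vortex, let the segment run to the hole of that vortex. Otherwise let it run to a small new hole. At most $2\eta+2k$ new holes are needed.

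Consider a hidden path with exactly one end in an arc $J$ of an old hole. Either it contains a terminal or a vertex of $A$, or it comes from a path in the vortex that meets one of the two bags at the ends of $J$. There are at most $2k+5\eta$ such paths, so we have an $O(\eta+k)$-drawing.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{vital}]
An $N\times N$ grid has treewidth $N$, so Theorem~\ref{construction} gives $\ell(k)\ge2^{\Omega(k^2)}$. Lemma~\ref{reduce} and Theorem~\ref{nest} give $\ell(k)\le2^{O(k^2)}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{protect}]
Capping holes does not change $t(\Sg,k)$, so assume that $\Sg$ has none.

We begin with the lower bound. Let $G$ be the graph of Theorem~\ref{construction}. If $g\ge2a^2$, then $G$ embeds in $\Sg$, with a handle or a crosscap at each crossing. Alternatively, we may delete a short edge of $L$ at each crossing, which leaves a plane graph with a vital linkage of order $a^2+2a$. In both cases a central vertex of the grid is $\lfloor N/2\rfloor$-protected and is not redundant. Hence $t(\Sg,k)\ge2^{\Omega(a^2)}$ whenever either $k\ge2a$ and $g\ge2a^2$, or $k\ge a^2+2a$. This proves the lower bound when $k+\min\{g,k^2\}$ is large. The remaining cases follow from $t(\Sg,k)\ge2$, which holds because a terminal can be $1$-protected.

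For the upper bound, suppose $v$ is $t$-protected but not redundant, and choose such an instance in $\Sg$ with $|V(G)|+|E(G)|$ minimum. Let $H$ be the union of the protecting cycles, and let $L$ be any $\Pi$-linkage. Then $L$ contains $v$, and so it meets every cycle of $H$. We could delete an edge outside $H\cup L$ or contract an edge of $H\cap L$, so $E(L)=E(G)-E(H)$. A vertex outside $L$ could be deleted or contracted along an edge of $H$, so $L$ spans $G$. Thus $L$ is vital.

Add a pendant edge at each terminal, running into a small new hole. This gives a $(g+2k)$-drawing with a nest of $t-1$ cycles, in which every hidden path contains a terminal. By Theorem~\ref{nest}, $t\le2^{O(k+g)}$, which is Mazoit's bound.

On the other hand, Lemma~\ref{makeweb} gives a chain of $t-1$ valleys. Its deeper half and the outer half of the cycles form a grid minor of order $\lfloor(t-1)/2\rfloor$. So $t\le2\ell(k)+2\le2^{O(k^2)}$ by Theorem~\ref{vital}. The smaller of the two estimates is the required bound.
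\end{proof}

\section{Nests on Surfaces with Holes}\label{technical}

It remains to prove Theorem~\ref{nest}. Let $\D$ be the disk of a web or of a flat grid in an $h$-drawing. For each foot $x$, let $A_x$ be the part of its link from $x$ until it next meets $\bd(\D)\cup\bd(\Sg)$. Remove the interior of $\D$ from $\Sg$ and cut along all these arcs. A resulting region is a \emph{rectangle} if it is a disk whose boundary contains exactly two sides of arcs.

An interval of feet is \emph{parallel} if each gap between consecutive members lies on a rectangle. The arcs of a parallel interval either all end on $\bd(\D)$ or all end on $\bd(\Sg)$. We call the interval \emph{returning} or \emph{escaping}, respectively.

\begin{lemma}\label{partition}
The feet can be partitioned into at most $6h$ parallel intervals. Each returning interval in this partition is an end of a band, and every escaping interval is $(1,h)$-thin.
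\end{lemma}

\begin{proof}
If a region $R$ has $s(R)$ sides of arcs, then
\[
\sum_R\bigl(\chi(R)-s(R)/2\bigr)=\chi(\Sg)-1\ge1-h.
\]
By (V3), no region is a disk with one side. A rectangle contributes $0$ to the sum, and every other region contributes at most $-s(R)/6$. So at most $6h$ gaps lie on regions other than rectangles. Split the feet at these gaps, or at an arbitrary gap if there are none. In the latter case the one interval is escaping, since $L$ has no cycle.

The arcs of a returning interval $I$ of this partition match it monotonically with an interval $I'$ of the partition. If $I'=I$, two consecutive feet would be matched, contrary to (V3). So these arcs form a band.

Let $J$ be a subinterval of an escaping interval. The far ends of its arcs and rectangles form an arc $J^*$ of $\bd(\Sg)$. Any other drawn part of $L$ that ends in $J^*$ lies inside one of the rectangles, and so has both ends in $J^*$. Hence each link with exactly one end in $J$ contains a hidden path with exactly one end in $J^*$. There are at most $h$ of these.
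\end{proof}

\begin{proof}[Proof of Theorem~\ref{nest}]
By Lemma~\ref{makeweb}, we may assume that there is a web of depth $t$. Let $M$ be given by Lemma~\ref{chain}. When we pass to a flat grid below, we delete all rungs outside it.

\begin{claim}\label{wide}
If the web has a band with at least $6N$ links, then it contains a flat grid of width $N$.
\end{claim}

\begin{proof}[Subproof]
Let $I$ be an end of the band. Suppose some pocket meets $\bd(\D)$ in a subinterval of $I$. A minimal such pocket belongs to a valley with consecutive feet. The other ends of their links are consecutive feet on the same path of $L$. By (V3) they are also joined by a valley, which closes a cycle in $L$.

So from each foot of $I$, the pocket extends past the left end or past the right end of $I$. By symmetry, at least $3N$ pockets extend to the left. Since pockets are nested or disjoint, this is true of the first $3N$ feet of $I$, and their depths strictly increase. The last $N$ of these feet are consecutive and have depth greater than $2N$. Their legs and $C_1,\dots,C_{2N}$ give the grid.
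\end{proof}

\begin{claim}\label{escape}
In any flat grid in an $h$-drawing, an escaping interval has $O(hM)$ feet.
\end{claim}

\begin{proof}[Subproof]
Suppose that $2M(6h+1)$ top feet form an escaping interval; bottom feet are symmetric. Pass to the flat grid formed by their columns. By Lemma~\ref{partition}, some $2M$ of its bottom feet form a parallel interval $J$. If $J$ is returning, its arcs lead to a disjoint interval of bottom feet. From there $L$ continues, still in parallel, up the columns and out to $\bd(\Sg)$. So in either case, for the flat grid formed by the $2M$ columns of $J$, both the top feet and the bottom feet are escaping intervals.

We turn this grid into a web. For $i\in[M]$, keep the rungs of rows $i$ and $2M+1-i$ between columns $i$ and $2M+1-i$, and contract the parts of these two columns between these two rows. This gives the cycle $C_i$. Delete all other rungs. Columns $M,M-1,\dots,1$ now form a chain with two $(1,h)$-thin sides, contrary to Lemma~\ref{chain}.
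\end{proof}

Consider any flat grid in an $h$-drawing. Apply Lemma~\ref{partition}, and treat each link that joins feet of escaping intervals as a band by itself. By Claim~\ref{escape}, the links containing no terminal are then partitioned into $O(h^2M)$ bands. By Lemma~\ref{grid}, the width of the grid is less than some $N=h^{O(1)}2^{O(k^2)}$ that depends only on $h$ and $k$. By Claim~\ref{wide}, every band of our web has fewer than $6N$ links.

Now apply Lemma~\ref{partition} to the web, and take a chain of $t$ valleys. It has a subchain of at least $t/(6h+1)$ valleys, each side of which lies within one interval of the partition. If this subchain had at least $\max\{6N,M\}$ valleys, both intervals would be escaping, contrary to Lemma~\ref{chain}. Thus
\[
t\le(6h+1)\max\{6N,M\}=h^{O(1)}2^{O(k^2)}.
\]

Finally, suppose that every hidden path contains a terminal. Then the link of every foot in an escaping interval ends at a terminal. So the first bound of Lemma~\ref{grid} applies with $B=6h$, and we may take $N=5^{6h}k+1$. The web has at least $2t$ feet. At most $2k$ of them are in escaping intervals, and fewer than $6N$ are in each returning interval. Hence $2t\le2k+36hN$, and so $t\le k\,2^{O(h)}$.
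\end{proof}

\end{document}
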